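\documentclass[reqno,10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\EX}{\mathsf{E}}
\newcommand{\PR}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\lo}{\mathrm{low}}
\newcommand{\hi}{\mathrm{high}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Land}{\mathfrak{L}}

\begin{document}

\title{SLE${}_4$ level lines as the limit of Liouville metrics}
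\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Liouville quantum gravity metric with parameter $\xi$ weighs Euclidean
length by $e^{\xi h}$, where $h$ is a Gaussian free field. We determine its
limit as $\xi\to\infty$, that is, as the matter central charge tends to $25$.
The logarithms of crossing distances, divided by $\xi$ and recentred, converge
in probability. The limit is conformally invariant and is governed by the
SLE${}_4$ level lines of the field. Liouville first passage percolation has
the same limit when $\xi\to\infty$ and the cutoff is removed, at any relative
speed.

The proof rests on a characterization of level lines. Consider any local,
translation invariant notion of connected level sets of the free field that
commutes with the addition of smooth functions and is tight at small scales.
We show that its crossing levels are those given by SLE${}_4$, up to one
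additive constant. No scale or conformal invariance, sign symmetry or Markov
property of curves is assumed.
\end{abstract}

\section{Introduction}

The planar Gaussian free field (GFF) has no values at points, yet it carries
two well developed kinds of geometry. The first is made of its level lines.
Schramm and Sheffield \cite{SS09,SS13} constructed them as SLE${}_4$ curves
across which the field jumps by a fixed amount. Izyurov and Kyt\"ol\"a
\cite{IK10} reduced the existence of such a coupling to two martingale
identities, and used Hadamard's formula to find the curve for many boundary
conditions; see also \cite{Dub09}. In that approach a level line is recognized
by its Markov property. This leaves open whether other reasonable notions of
level set, which come with no such property, must lead to the same curves.

The second geometry is metric. Let $h$ be a whole-plane GFF and let $h^\eps$ be
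its convolution with $\rho_\eps(z)=(\pi\eps^2)^{-1}e^{-|z|^2/\eps^2}$.
Liouville first passage percolation $D^{\xi,\eps}$ gives a path $P$ the length
$\int_P e^{\xi h^\eps}|\ud z|$. After rescaling it converges, as $\eps\to0$, to
the Liouville metric $D^\xi$, for every $\xi>0$
\cite{DDDF20,GM21,DG23a,DG23b}. The associated matter central charge is less
than $25$, and tends to $25$ as $\xi\to\infty$.

For a continuous function $f$, Laplace's method gives
\begin{equation}\label{eq:laplace}
\frac1\xi\log\,\inf_P\int_P e^{\xi f}|\ud z|\;\longrightarrow\;
\inf_P\,\max_P f\qquad(\xi\to\infty),
\end{equation}
where $P$ runs over the paths crossing a given region. The right-hand side is
the level at which the sublevel sets of $f$ begin to cross. The metric $D^\xi$
is not of this form, since its cutoff is removed before $\xi$ grows. We prove
that \eqref{eq:laplace} holds for it nevertheless, with level sets understood
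in the sense of SLE${}_4$.

Given a smooth embedding $\psi:[-2,2]^2\to\bC$, put
\[ Q_s=\psi\big([-1-s,1+s]\times[-2+s,2-s]\big),\qquad 0\le s\le 1 . \]
These quadrilaterals get harder to cross from left to right as $s$ increases.
Write $D^\xi(Q_s)$ and $D^{\xi,\eps}(Q_s)$ for the infimum of the lengths of
left--right crossings inside $Q_s$.

\begin{theorem}\label{thm:main}
There are constants $a(\xi)$ and $a(\xi,\eps)$ with the following property.
For every $\psi$, and every $s\in(0,1)$ outside a countable set depending only
on $\psi$, there is a finite random variable $X_h(Q_s)$ such that, in
probability,
\begin{align*}
\xi^{-1}\log D^{\xi}(Q_s)-a(\xi)&\longrightarrow X_h(Q_s)
  &&\text{as }\xi\to\infty,\\
\xi^{-1}\log D^{\xi,\eps}(Q_s)-a(\xi,\eps)&\longrightarrow X_h(Q_s)
  &&\text{as }(\xi,\eps)\to(\infty,0).
\end{align*}
The limit has the following properties.
\begin{itemize}
\item[(i)] It is a function of the restriction of $h$ to any neighbourhood of
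$Q_s$, so it is defined for free fields with any boundary conditions. For
constants $b$ one has $X_{h+b}=X_h+b$.
\item[(ii)] If $\varphi$ is conformal near $\psi([-2,2]^2)$, then
$X_{h\circ\varphi}(Q_s)=X_h(\varphi(Q_s))$ almost surely.
\item[(iii)] Let $\Phi$ be a GFF with the Schramm--Sheffield boundary values
$\pm\lambda$ in a Jordan domain containing $\psi([-2,2]^2)$, and let $\gamma$
be its SLE${}_4$ level line. Almost surely, $X_\Phi(Q_s)\le0$ if $\gamma$
crosses some $Q_{s'}$, $s'>s$, from left to right, and $X_\Phi(Q_s)\ge0$ if
$\gamma$ crosses some $Q_{s'}$, $s'<s$, from top to bottom.
\end{itemize}
\end{theorem}

Thus, in the normalized metric, it costs at most $e^{o(\xi)}$ to travel along
an arc of $\gamma$ and at least $e^{-o(\xi)}$ to pass across it. The main step
towards Theorem~\ref{thm:main} answers the question raised in the first
paragraph. It is stated precisely as Theorem~\ref{thm:rigid}, and informally
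it says:
\begin{quotation}
\noindent Take any local way of deciding which continua lie below a given level
of the free field. If it commutes with translations and with the addition of
smooth functions, and does not degenerate at small scales, then its crossing
levels are $X_h$ plus a constant.
\end{quotation}

\begin{remark}
The convergence in Theorem~\ref{thm:main} is that of crossings of
quadrilaterals, as is customary for limits of percolation \cite{SSm11}. We
prove nothing about distances between points or about geodesics. The proof
gives no rate, and it does not compute the centring constants.
\end{remark}

Sections~\ref{sec:gff} and \ref{sec:lqg} collect the results that we quote.
Section~\ref{sec:land} introduces landscapes, which are the possible limits of
level sets of continuous functions, and the conditions under which we couple
them with the field. Section~\ref{sec:rigid} proves the characterization.
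Section~\ref{sec:metric} deduces Theorem~\ref{thm:main} by an induction over
scales in which the characterization itself supplies the tightness. The
estimate that starts the induction is in Appendix~\ref{app:base}, and a
deterministic approximation is in Appendix~\ref{app:real}.

\subsubsection*{Relation to other work}
Ding, Gwynne and Sep\'ulveda \cite{DGS21} used level sets of the free field to
show that the distance exponent is positive for every $\xi$. Ang and Gwynne
\cite{AG23} coupled supercritical Liouville surfaces with CLE${}_4$. To our
knowledge, neither the convergence nor the tightness of the recentred
$\xi^{-1}\log D^\xi$ was known. The conformally invariant metric on CLE${}_4$
loops \cite{KKMT26} adds up along paths, whereas our limit takes maxima, and we
do not use it. Universality of SLE${}_4$ for uniformly convex gradient models
is due to Miller \cite{Mil10}. Like \cite{SS09}, that work relies on the Markov
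property and the sign symmetry of the lattice field. Liouville first passage
percolation has neither.

Several ideas are borrowed. The plan of improving an optimal comparison
constant by adding bump functions is that of Gwynne and Miller \cite{GM21},
and counting the modified configurations follows Ding and Gwynne \cite{DG23b}.
The treatment of unknown centrings in Proposition~\ref{prop:finite} is
modelled on \cite{DG23c}. In those works it is enough to shorten a geodesic in
some places. A maximum improves only if all its bottlenecks do, so we prove a
strict inequality for a boundary exponent instead. Appendix~\ref{app:base}
combines the martingale property of the mean, which is the first condition of
\cite{IK10} and was applied to level sets in \cite{DL18}, with a bound in the
spirit of greedy lattice animals \cite{CGGK93}.

\subsection{Free fields and level lines}\label{sec:gff}
Covariances are normalized to behave like $-\log|z-w|$. Accordingly
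$(f_1,f_2)_\nabla=\frac1{2\pi}\int\nabla f_1\cdot\nabla f_2$ and
$\lambda=\pi/2$. The letter $g$ denotes a zero boundary GFF in a domain $D$.
Circle averages are written $g_r(z)$ and $h_r(z)$, and the additive constant of
$h$ is fixed by taking $h_1(0)$ to be an independent standard Gaussian. On an
open set $V\Subset D$, the laws of $h$, $g$ and $g+\phi$ ($\phi$ smooth) are
equivalent. ``Almost every field on $V$'' refers to this class of measures.
For $\phi\in C_c^\infty(D)$ the Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\PR[g\in E+\phi]=\EX\big[\mathbf 1_E(g)\,
e^{-(g,\phi)_\nabla-\|\phi\|_\nabla^2/2}\big].
\end{equation}
By the Gaussian zero--one law \cite[Section 2.5]{Bog98}, if $\PR[g\in E]>0$ and
$p>0$, there are finitely many $\phi_i\in C_c^\infty(D)$ with
\begin{equation}\label{eq:01}
\PR[\,g+\phi_i\in E\text{ for some }i\,]\ge1-p .
\end{equation}
Let $\bS=\mathbb R\times(0,\pi)$.

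\begin{proposition}\label{prop:dec}
Let $F_j$ be functions of the field with values in $[0,1]$. Then
$\EX\prod_jF_j\le\prod_j(\EX F_j)^{1/q}$ in the following cases.
\begin{itemize}
\item[(a)] $D=\bS$, $F_j$ depends on $g$ in $I_j\times(0,\pi)$, the intervals
$I_j$ are at distance at least $L$ from each other, and $q=\coth(L/2)$.
\item[(b)] $F_j$ depends on the field in $V_j$ modulo constants, and $q$ is an
absolute constant. Here the $V_j$ are disjoint discs whose doubles lie in $D$
or, for the field $h$, disjoint annuli of the form $\{r/2<|z-w|<3r\}$.
\end{itemize}
\end{proposition}
\begin{proof}
By \cite[Theorem 1]{CDP15}, $\EX\prod F_j\le\prod\|F_j\|_q$ provided that
$\mathrm{Var}\sum Z_j\le q\sum\mathrm{Var}\,Z_j$ for all linear functionals
$Z_j$ of the respective arguments. In (a), the sine coefficients of $g$ are
independent Ornstein--Uhlenbeck processes of rates $1,2,\dots$. The correlation
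of $Z_j$ and $Z_k$ is therefore at most $e^{-L|j-k|}$, and we sum over $k$. In
(b), every $F\in H^1(V_j)$ extends, after subtraction of a constant, to a
compactly supported function of comparable energy. Hence
$|Z_j(F)|\le C(\mathrm{Var}\,Z_j)^{1/2}\|\nabla F\|_{L^2(V_j)}$, and
Cauchy--Schwarz concludes.
\end{proof}

Let $D$ be simply connected with its boundary divided into arcs $l^\pm$, and
let $m$ be the bounded harmonic function equal to $\pm\lambda$ on $l^\pm$. By
\cite{SS13}, the level line $\gamma$ of $g+m$ is an SLE${}_4$ determined by
$g$. It cuts $D$ into domains $D^\pm$ adjacent to $l^\pm$. Given $\gamma$, the
field $g+m\mp\lambda$ is a zero boundary GFF in $D^\pm$. Taking expectations,
\begin{equation}\label{eq:hm}
\PR[z\in D^\pm]=\text{harmonic measure of $l^\pm$ seen from $z$.}
\end{equation}
The curve follows any given smooth crosscut between its endpoints arbitrarily
closely with positive probability \cite[Section 2]{MW17}.

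Let $D$ be an equilateral triangle, and let $\Pi_n$ be the orthogonal
projection onto piecewise linear functions on its $n$th dyadic subdivision.
By \cite[Theorem 1.2]{SS13}, the zero contour line of $\Pi_ng+m_n$ converges to
$\gamma$ in probability, uniformly as a curve, where $m_n$ is the discrete
harmonic counterpart of $m$. The marked points may be rounded to midpoints of
edges, because M\"obius maps act continuously in probability on functions of
$g$. The positive side of the contour line increases with $\Pi_ng$, whose
covariances are nonnegative. Pitt's inequality \cite{Pit82} therefore gives,
for any two choices of arcs,
\begin{equation}\label{eq:FKG}
\PR[z\in D_1^-,\ w\in D_2^+]\le\PR[z\in D_1^-]\;\PR[w\in D_2^+].
\end{equation}

For $b_1,b_2>0$ with $b_1+b_2\ge2\lambda$, the two-valued set $A_{-b_1,b_2}$ is
a closed set determined by $g$ and connected to $\partial D$
\cite{ASW19,AS18}. Each complementary component has a label $-b_1$ or $b_2$.
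Given the set and the labels, $g$ is the label function plus independent zero
boundary fields in the components. We use three further facts from these
papers.
\begin{itemize}
\item[(T1)] The label at a point and the loss of log conformal radius are
distributed as the exit position and exit time of Brownian motion from
$(-b_1,b_2)$. So, with probability tending to $1$ as $\delta\to0$, a given
compact set lies in one component of $D\setminus A_{-\delta,2\lambda-\delta}$,
of label $-\delta$.
\item[(T2)] $A_{-2\lambda,2\lambda}$ is a CLE${}_4$ carpet. The components
meeting a given compact set have relatively compact union in $D$.
\item[(T3)] For $A_{-\lambda,\lambda}$, every boundary arc contains a point
accessible from components of both labels. Indeed, components are Jordan
domains, and each excursion of a level line from the boundary separates two
components of different labels \cite[Section 3.2.1]{AS18}.
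\end{itemize}

\subsection{Liouville metrics}\label{sec:lqg}
Fix $\xi$. By \cite[Theorem 1.3]{DG23b} there are constants $\mathfrak a_\eps$
such that $\mathfrak a_\eps^{-1}D^{\xi,\eps}\to D^\xi$ in probability, for the
field $h+\phi$ with any bounded continuous $\phi$. The convergence is
$\Gamma$-convergence on $\bC\times\bC$: the limit at $(z,w)$ is at most the
lower limit along any sequence tending to $(z,w)$, and is attained along some
sequence. The limit is a lower semicontinuous length metric, possibly with
infinite values. Adding $\phi$ to the field multiplies its length element by
$e^{\xi\phi}$, and $0<D^\xi(Q_s)<\infty$; see \cite{DG23b,Pfe21}. It follows
that for $s<s'$, with probability tending to $1$ as $\eps\to0$,
\begin{equation}\label{eq:sandwich}
\mathfrak a_\eps^{-1}D^{\xi,\eps}(Q_s)\le2D^\xi(Q_{s'}),\qquad
D^\xi(Q_s)\le2\,\mathfrak a_\eps^{-1}D^{\xi,\eps}(Q_{s'}).
\end{equation}
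To see this, apply the convergence to the endpoints of a crossing of $Q_{s'}$
and to $h+M\phi$. Here $\phi\ge0$ vanishes near $Q_{s'}$ and equals $1$ on a
thin ring just around it. For large $M$ the ring is too expensive to cross, so
a nearly shortest path between these endpoints crosses $Q_s$.

\section{Couplings of landscapes and free fields}\label{sec:land}

\subsection{Landscapes}
A continuum is a compact connected set with more than one point. The continua
in an open set $U$ form a locally compact separable space $\cK(U)$ under the
Hausdorff distance. For $f\in C(U)$ put $\lo^f(K)=\max_Kf$ and
$\hi^f(K)=\min_Kf$. For a family of continua, $\lo$ always denotes the infimum
and $\hi$ the supremum over its members.

We say that $f_n\in C(U)$ converge to a \emph{landscape} $c$ if, for every
$\phi\in C(U)$, there are a lower semicontinuous $\lo^{c+\phi}$ and an upper
semicontinuous $\hi^{c+\phi}$ from $\cK(U)$ to $[-\infty,\infty]$ such that
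\begin{equation}\label{eq:gamma}
\begin{aligned}
\lo^{c+\phi}(\overline\cO)&\le\liminf\lo^{f_n+\phi}(\cO)
 \le\limsup\lo^{f_n+\phi}(\cO)\le\lo^{c+\phi}(\cO),\\
\hi^{c+\phi}(\cO)&\le\liminf\hi^{f_n+\phi}(\cO)
 \le\limsup\hi^{f_n+\phi}(\cO)\le\hi^{c+\phi}(\overline\cO)
\end{aligned}
\end{equation}
for all open relatively compact $\cO\subset\cK(U)$. The landscape is the
collection of these functions. This is again $\Gamma$-convergence, which is
compact and metrizable, and the dependence on $\phi$ is $1$-Lipschitz. Hence
landscapes form a compact metrizable space $\Land(U)$. Addition of a continuous
function, change of sign, restriction and composition with a homeomorphism are
continuous operations on landscapes.

A continuum is \emph{$u$-high} if $\hi^c(K)\ge u$, and \emph{$u$-low} if
$\lo^c(K)\le u$. Topological arguments will be made with a sequence
$f_n\to c$. Call $(K_n)$ a \emph{$u$-sequence} if the continua $K_n$ stay in a
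compact subset of $U$ and $f_n\ge u-o(1)$ on $K_n$. By \eqref{eq:gamma}:
\begin{quotation}
\noindent Every $u$-high continuum is the limit of a $u$-sequence, and every
continuum that is a subsequential limit of a $u$-sequence is $u$-high.
\end{quotation}
For example, a $u$-high continuum that crosses a region with room to spare
contains a $u$-high crossing of that region. If a compact family has no
$u$-high member, then for large $n$ it has no member inside $\{f_n\ge u\}$.

Let $X^c(s)$ and $Y^c(s)$ be the values of $\lo^c$ on the left--right and on
the top--bottom crossings of $Q_s$. The first is nondecreasing in $s$ and the
second is nonincreasing. Planar duality for $f_n$ gives
\begin{equation}\label{eq:dual}
X^c(s)\le-Y^{-c}(s)\le X^c(s')\qquad(s<s').
\end{equation}

\subsection{Basic conditions}
A \emph{rule} $\nu$ in $U$ assigns, to each open $V\Subset U$ and almost every
field $g$ on $V$, a probability measure $\nu_g$ on $\Land(V)$, measurably in
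$g$. We require:
\begin{itemize}
\item[(Loc)] The assignment commutes with restriction. Under $\nu_g$, the
restrictions to open sets with disjoint closures are independent.
\item[(Add)] For each smooth $\phi$, the measure $\nu_{g+\phi}$ is the image of
$\nu_g$ under $c\mapsto c+\phi$.
\end{itemize}
A rule couples a landscape with any free field in any subdomain of $U$, and it
can be transported by conformal maps. The \emph{dual rule} $\nu^\dagger_g$ is
the law of $-c$ under $\nu_{-g}$. By (Add), formula \eqref{eq:CM} holds for
events involving $(g,c)$ if both are shifted by $\phi$. By (Loc),
Proposition~\ref{prop:dec} holds for such events too: apply it to their
conditional probabilities given $g$.

Let $\cO_r$ be the family of continua in $\{r/2<|z|<3r\}$ that meet both
$\{|z|<r\}$ and $\{|z|>2r\}$. For rules in $\bC$ we consider two more
conditions. The absolute constant $p_0>0$ is fixed in
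Proposition~\ref{prop:finite}.
\begin{itemize}
\item[(Tra)] The rule commutes with translations.
\item[(Tig)] There are $W<\infty$ and $a_k\in[-\infty,\infty]$, with $a_1$
finite, such that for every $r=8^{-k}$, $k\ge1$, the landscape coupled with $h$
satisfies
\[ \PR\big[\hi^c(\cO_r)\le h_r(0)+a_k+W,\ \
\lo^c(\cO_r)\ge h_r(0)+a_k-W\big]\ge1-p_0. \]
\end{itemize}

The \emph{boundary constant} $\Lambda$ of a rule is the infimum of the $u$ with
the following property. In every simply connected $D\Subset U$, with zero
boundary values, almost surely the $u$-high continua that meet a given compact
set have relatively compact union in $D$. Let $\Lambda^\dagger$ be the boundary
constant of $\nu^\dagger$. We call the rule \emph{normalized} if
$\Lambda\le\lambda$ and $\Lambda^\dagger\le\lambda$.

\begin{theorem}\label{thm:rigid}
(a) A rule satisfying (Tra) and (Tig) becomes normalized when a suitable real
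constant is subtracted from the landscape.

(b) Let $c_1,c_2$ be coupled with the same field by normalized rules in a
neighbourhood of $\psi([-2,2]^2)$. Then almost surely
$X^{c_2}(s)\le X^{c_1}(s')$ for all $0<s<s'<1$.
\end{theorem}

By (b), all normalized rules have the same crossing levels at points of
continuity. Taking conditionally independent copies shows that these levels
are functions of the field.

\subsection{Example: piecewise linear approximations}\label{sec:ref}

\begin{proposition}\label{prop:limit}
Let $f_n[g]\in C(U)$ depend measurably on a free field in $U$. Suppose that, up
to errors in $\Land$ that tend to $0$ in probability, $f_n[g]|_{V'}$ is a
function of $g|_V$ whenever $V'\Subset V$, and $f_n[g+\phi]=f_n[g]+\phi$ for
$\phi\in C_c^\infty(U)$. Then every subsequential limit of $(g,f_n[g])$ is
given by a rule.
\end{proposition}
\begin{proof}
For a continuous function $F$ on $\Land(V')$, the variable
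$\EX[F(c)\,|\,g]$ is the weak-$*$ limit in $L^\infty$ of $F(f_n[g])$. It is
therefore a function of $g|_V$. Weak-$*$ limits depend only on the class of the
measure, so they commute with shifts by $\phi$, which gives (Add). The joint
law of the restrictions of $g$ to finitely many relatively compact sets with
disjoint closures is equivalent to the product of its marginals. Under a
product measure, the weak-$*$ limit of a product of functions of different
coordinates is the product of their limits. This gives the independence in
(Loc).
\end{proof}

The projections $\Pi_ng$ satisfy these hypotheses, by standard finite element
estimates \cite{BS08}. First, $\Pi_n\phi\to\phi$ uniformly for
$\phi\in C_c^\infty$. Second, let $\chi\in C_c^\infty(V)$ equal $1$ near
$\overline{V'}$ and let $\|F\|_\nabla=1$. Near $\overline{V'}$ the function
$\Pi_n((1-\chi)F)$ is discrete harmonic and has $L^2$ norm $O(2^{-n})$, so it
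is $O(2^{-n})$ on $V'$. Thus $\Pi_n((1-\chi)g)$ has variance $O(4^{-n})$ at
each vertex there, and it tends to $0$ uniformly in probability.

We fix a subsequential limit and transport it conformally to $\bS$. This is the
\emph{reference rule} $\tilde\nu$, with landscapes $\tilde c$. By linearity,
$\tilde\nu^\dagger=\tilde\nu$.

Say that a rule has a \emph{barrier at $u$} in $D$ if, for each choice of
$l^\pm$, almost surely no $u$-high continuum of the landscape coupled with $g$
meets both $D^+$ and $D^-$. The reference rule has a barrier at every
$u>\lambda$. Indeed $m_n\ge-\lambda$, so the set $\{\Pi_ng>\lambda\}$ misses
the contour line of $\Pi_ng+m_n$.

\subsection{Consequences of a finite boundary constant}

\begin{proposition}\label{prop:trap}
Let $c$ be coupled by a rule with a zero boundary field $g$ in a simply
connected domain $D$. In (a) and (c), assume $D\Subset U$.
\begin{itemize}
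\item[(a)] If $O$ is a component of label $b$ of a two-valued set and
$u>\Lambda+b$, then every $u$-high continuum meeting $O$ is contained in $O$.
The same holds for the landscape $c+m$, with $O=D^-$ and $b=-\lambda$. In
particular there is a barrier at every $u>\Lambda$.
\item[(b)] For a compact $L\subset D$ and $d,p>0$ there is $M$, independent of
the rule and of $u$, with the following property. If the rule has a barrier at
$u$, then with probability at least $1-p$ no continuum in $L$ of diameter at
least $d$ is $(u+M)$-high.
\item[(c)] Let $J\times[0,1]$ parametrize a collar of a boundary arc. For $p>0$
there is $\theta>0$, independent of the rule, with the following property.
With probability at least $1-p$, no continuum joining the two ends of the layer
$J\times(0,\theta]$ inside that layer is $u$-high for any $u>\Lambda-\lambda$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) By (Loc) and (Add), given $O$ and $b$, the rule couples $c|_O-b$ with a
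zero boundary field in $O$. A $u$-high continuum that meets $O$ and leaves it
contains $u$-high continua in $O$ going from a fixed compact set to points
arbitrarily near $\partial O$. The definition of $\Lambda$ excludes this. For
the barrier, use $m\ge-\lambda$.

(b) It suffices to treat crossings in the short direction of finitely many
rectangles. For each of them, let $E$ be the event that both $D^+$ and $D^-$
contain a crossing in the long direction. It has positive probability. If
$g+\phi\in E$, the barrier for $(g+\phi,c+\phi)$ excludes
$(u+\|\phi\|_\infty)$-high short crossings. Now apply \eqref{eq:01}.

(c) By (T3), when $\theta$ is small, with probability at least $1-p$ the layer
is cut by two paths lying in components of $D\setminus A_{-\lambda,\lambda}$ of
different labels. Apply (a).
\end{proof}

Applied to $\nu^\dagger$, the proposition gives the corresponding statements
for low continua. We use it in any convenient conformal coordinate.

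\begin{proposition}\label{prop:finite}
If $p_0$ is small enough, (Tra) and (Tig) imply $\Lambda<\infty$ and
$\Lambda^\dagger<\infty$.
\end{proposition}
\begin{proof}
Let $\mu_N$ be a median of $a_N,\dots,a_{2N-1}$, and let
$\mu\in[-\infty,\infty]$ be a limit point of $(\mu_N)$. We show that
$\Lambda\le\mu+W+C$ for an absolute constant $C$.

Let $A=A_{-2\lambda,2\lambda}$ in $D$, and fix a compact subset of $D$. It
contains $O(8^{4N})$ points $z$ of the grid $8^{-2N}\bZ^2$. For each of them
consider the radii $r=8^{-k}$ with $N\le k<2N$.

For the field $h$, Proposition~\ref{prop:dec}(b) bounds the probability that
the event in (Tig), centred at $z$, fails for at least $N/4$ radii by
$2^Np_0^{N/4q}$. Choose $p_0$ so that this is at most $8^{-5N}$. Then almost
surely, for large $N$, this happens at no $z$. By absolute continuity the same
is true for $g$.

Now condition on $A$ and its labels, and let $\dist(z,A)\le8^{-2N}$. Every
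circle around $z$ of radius in $(r/2,3r)$ meets $A$. For
$F\in H_0^1(D\setminus A)$, the Poincar\'e inequality therefore bounds
$|F_r(z)|^2$ by a constant times the energy of $F$ in this annulus. The annuli
are disjoint. So the Gaussian vector $(g_r(z))_r$ has covariance at most a
constant times the identity, and its means are at most $2\lambda$. For large
$C$, the probability that at least $N/4$ of its entries exceed $C$ is at most
$8^{-5N}$. Almost surely, for large $N$, this too happens at no $z$.

At least $N/2$ radii have $a_k\le\mu_N$. Hence each grid point near $A$ has a
radius at which $\hi^c(z+\cO_r)\le C+\mu_N+W$. Letting $N\to\infty$ along the
subsequence, we see that no $u$-high continuum with $u>\mu+W+C$ meets $A$. By
(T2), $\Lambda\le\mu+W+C$. In the same way $\Lambda^\dagger\le-\mu+W+C$.

If $\mu=-\infty$, then by Proposition~\ref{prop:trap}(b) no continuum is
$u$-high for any real $u$. Duality gives $\lo^c(\cO_{1/8})=-\infty$, which
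contradicts (Tig) with $k=1$. The case $\mu=+\infty$ is symmetric.
\end{proof}

\section{The basic conditions determine the crossing levels}\label{sec:rigid}

In Sections~\ref{sec:fav}--\ref{sec:const} the rule $\nu$ satisfies (Tra) and
(Tig). We shall prove that
\begin{equation}\label{eq:goal}
\Lambda+\Lambda^\dagger\le2\lambda .
\end{equation}
Subtracting $t$ from $c$ lowers $\Lambda$ by $t$ and raises $\Lambda^\dagger$
by $t$. So \eqref{eq:goal} and Proposition~\ref{prop:finite} give
Theorem~\ref{thm:rigid}(a).

The idea is the following. A high continuum is stopped by level lines, so by
\eqref{eq:hm} it approaches a given boundary point with exponent at least $1$.
If $\Lambda$ is too large, then at many scales one can insert a gate which
stops the high continua of $c$ and lets those of $\tilde c$ pass. This makes
the exponent strictly larger than $1$, even slightly below the level $\Lambda$,
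and then no boundary point is reached.

\subsection{Favourable scales}\label{sec:fav}
Let $r=2^{-i}$, let $g$ be a zero boundary GFF in $B(0,4r)$, and take
$\psi(z)=rz$. Given $g$, sample $c$ from $\nu_g$ and $c'$ from $\nu_{-g}$
independently. For an integer $n_0$ put $s_j=j/n_0$ and
\[ \Sigma_j=X^c(s_{j+1})+Y^{c'}(s_j),\qquad 0\le j<n_0. \]
Call the scale $r$ \emph{$t$-favourable} for $\nu$ if
$\PR[\min_j\Sigma_j\le2t]\ge\frac14$.

\begin{proposition}\label{prop:key}
If, for some $n_0$, the set of $i$ for which $2^{-i}$ is $t$-favourable has
upper density at least $\frac12$, then $\Lambda\le\lambda+t$.
\end{proposition}

Let us deduce \eqref{eq:goal}. For the dual rule, the pair $(c,c')$ is replaced
by $(-c',-c)$. By \eqref{eq:dual},
\[ \Sigma_j+\Sigma_j^\dagger\le\big(X^c(s_{j+1})-X^c(s_j)\big)
+\big(Y^{c'}(s_j)-Y^{c'}(s_{j+1})\big). \]
The sum over $j$ telescopes. By Proposition~\ref{prop:trap}(b) it is at most a
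constant independent of $r$, with probability at least $\frac12$. Given
$\tau>0$, take $n_0$ so large that on this event
$\Sigma_j+\Sigma_j^\dagger\le4\tau$ for some $j$. Then for every real $t$, each
scale is $(t+\tau)$-favourable for $\nu$ or $(-t+\tau)$-favourable for
$\nu^\dagger$. Hence $\Lambda\le\lambda+t+\tau$ or
$\Lambda^\dagger\le\lambda-t+\tau$. Since $t$ and $\tau$ are arbitrary,
\eqref{eq:goal} follows.

To prove Proposition~\ref{prop:key} we may take $t=0$, and we then say simply
``favourable''. Assume for contradiction that $\Delta=\Lambda-\lambda>0$, and
put
\[ u=\Lambda-\delta,\qquad 0<\delta<\min(\Delta/8,\lambda/2). \]
Let $\varphi$ map $\bS$ conformally onto a bounded domain $D$. Pull $(g,c)$
back to $\bS$, and sample $\tilde c$ from $\tilde\nu_g$, conditionally
independently of $c$. Let $f_n\to c$ and $\tilde f_n\to\tilde c$. Constants
below may depend on $\nu$ and $n_0$, but not on $\varphi$ unless we say so.

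\subsection{Modifications in a block}
The $k$th \emph{block} is $B_k=(8k,8k+7)\times(0,\pi)$. Its left, middle and
right parts lie over the intervals $8k+[\frac12,\frac52]$,
$8k+[\frac52,\frac92]$ and $8k+[\frac92,\frac{13}2]$. Let $z_k$ and $z_k'$ be
the centres of the left and right parts. The block is \emph{closed} for a
landscape if no $u$-high continuum in the middle part joins its vertical sides.

Let $d_k$ be the value of $|\varphi'|$ at the centre of $B_k$. By Koebe's
theorem, $d_{k\pm1}\le C_0d_k$ with an absolute constant $C_0\ge2$. Given
$r_0>0$, call $B_k$ \emph{favourable} if $[r_0d_k/C_0,\,r_0d_k]$ contains a
favourable scale.

\begin{proposition}\label{prop:mod}
For every $p>0$ there are $C,r_0,\theta>0$, independent of $k$ and $\delta$,
with the following property. There are a set $\mathcal F_k$ of at most $C$
functions in $C_c^\infty(B_k)$ and an event $\cG_k$ of probability at least
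$1-p$, determined by $(g,c,\tilde c)$ in $B_k$. On $\cG_k$ we have
$\|\phi\|_\nabla^2+|(g,\phi)_\nabla|\le C$ for all $\phi\in\mathcal F_k$, and
the following statements hold for large $n$.
\begin{itemize}
\item[(a)] For some $\phi\ge0$ in $\mathcal F_k$, the set
$\{f_n+\phi\ge\Lambda\}$ contains Jordan curves around $z_k$ and around $z_k'$.
They lie in $B_k$, at distance at least $\theta/2$ from $\partial\bS$. Every
$u$-sequence crossing the left part eventually meets the first curve, and every
$u$-sequence crossing the right part eventually meets the second.
\item[(b)] If $B_k$ is favourable, the same is true for some
$\phi\in\mathcal F_k$ which is nonnegative outside the middle part and has two
more properties. The block is closed for $c+\phi$. The set
$\{\tilde f_n+\phi\ge\lambda+\Delta/8\}$ contains a continuum in $B_k$, at
distance at least $\theta/2$ from $\partial\bS$, that surrounds both $z_k$ and
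$z_k'$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $k=0$. The event $\cG_0$ is the intersection of the events chosen in the
steps below, each with probability close to $1$. We prove (b). For (a), omit
the gate and the trees $N_1,N_2$, and take for $P_1,P_2$ the two I-shapes.

\emph{The gate.} Let $r\in[r_0d_0/C_0,r_0d_0]$ be a favourable scale and let
$w\in(3,4)\times(1,2)$. Work for the moment in $D$, with
$\psi(z)=\varphi(w)+rz$, and sample $c'$ from $\nu_{-g}$. In
$B(\varphi(w),4r)$ the field is a zero boundary GFF plus an independent
harmonic function. With probability at least $\frac12$, the oscillation of that
function on $B(\varphi(w),\frac72r)$ is at most an absolute constant. The
$\Sigma_j$ do not change when a constant is added to $g$. So by (Tra) and
\eqref{eq:CM}, the event $\{\min_j\Sigma_j\le0\}$ has probability at least an
absolute constant $2p_1>0$.

Let $t_0<\dots<t_5$ divide $[s_j,s_{j+1}]$ into five equal parts. By
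\eqref{eq:dual}, $X^{\tilde c}(t_3)+Y^{-\tilde c}(t_2)\ge0$. Hence
$\Sigma_j\le0$ implies $X^c(t_5)\le X^{\tilde c}(t_3)$ or
$Y^{c'}(t_0)\le Y^{-\tilde c}(t_2)$. The triple $(-g,c',-\tilde c)$ has the law
of $(g,c,\tilde c)$. Therefore, with probability at least $p_1$, there is $j$
with
\begin{equation}\label{eq:gate}
X^c(t_5)\le X^{\tilde c}(t_3)\qquad\text{or}\qquad
Y^c(t_0)\le Y^{\tilde c}(t_2).
\end{equation}
This event is local and unchanged by adding constants. Fix sufficiently many
points $w$, and then take $r_0$ small. By Proposition~\ref{prop:dec}(b), with
probability close to $1$, \eqref{eq:gate} holds at one of them.

Put $(H,V)=(Q_{t_3},Q_{t_4})$ in the first case and $(H,V)=(Q_{t_2},Q_{t_1})$
in the second, and carry these sets to $\bS$. They form a cross. Each has two
opposite sides, its \emph{ends}, which are disjoint from the other set. Let $b$
be the left-hand side of the inequality that holds in \eqref{eq:gate}. For
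large $n$,
\begin{equation}\label{eq:gate2}
\begin{aligned}
\tilde f_n&>b-\Delta/8&&\text{on a path in $H$ joining its ends,}\\
f_n&<b+\Delta/8&&\text{on a path in $V$ joining its ends.}
\end{aligned}
\end{equation}

\emph{The boundary layers.} Consider the six layers of width $\theta$ along
$\partial\bS$ over $[1,2]$, $[3,4]$ and $[5,6]$. By
Proposition~\ref{prop:trap}(c) we can choose $\theta<\frac12$ so that, with
probability close to $1$, none of them has a $(\Lambda-\lambda/2)$-high
lengthwise crossing.

\emph{The trees.} Draw four disjoint piecewise smooth trees. The tree $P_1$
consists of the I-shape
$([1,2]\times\{\theta,\pi-\theta\})\cup(\{\frac32\}\times[\theta,\pi-\theta])$,
one end of $H$, and an arc joining them. The tree $P_2$ is made in the same way
from the I-shape over $[5,6]$ and the other end of $H$. The tree $N_1$ consists
of $[3,4]\times\{\theta\}$, one end of $V$, and an arc joining them in
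$[3,4]\times[\theta,\pi-\theta]$. The tree $N_2$ is made in the same way from
$[3,4]\times\{\pi-\theta\}$ and the other end of $V$. Apart from their
endpoints, the arcs avoid $H\cup V$ and the layers. This is possible because
the ends of $H$ and $V$ alternate around the cross.

Take $d<\theta/2$ so small that the $d$-neighbourhoods of the trees are Jordan
domains with disjoint closures. We also require that those of $P_1,P_2$ stay
away from $V$ and from the layers over $[3,4]$, and that those of $N_1,N_2$
stay away from $H$. By Koebe's theorem the charts $\varphi^{-1}\circ\psi$ form
a precompact family of embeddings. So $d$, and the derivatives of the cutoff
functions used below, can be bounded uniformly in $\varphi$.

\emph{The function.} Apply Proposition~\ref{prop:trap}(b) to
$\nu,\nu^\dagger$ and $\tilde\nu$. It gives $M$ such that, with probability
close to $1$, $|b|\le M$ and no continuum of diameter at least $d/2$ in
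$[\frac12,\frac{13}2]\times[\frac\theta4,\pi-\frac\theta4]$ is $M$-high or
$(-M)$-low for $c$ or $\tilde c$. Choose $b'\in\frac\Delta4\bZ$ with
$b+b'\in[\lambda+\frac\Delta4,\lambda+\frac\Delta2]$. Choose
$\phi\in C_c^\infty(B_0)$ such that
\begin{itemize}
\item $\phi\ge b'$ on $H$, and $\phi\le b'$ on $V$;
\item $\phi\ge M+\Lambda$ on the $d$-neighbourhoods of $P_1,P_2$, and
$\phi\le-M$ on those of $N_1,N_2$;
\item $\phi\ge0$ outside the middle part, and $\phi\le0$ on the layers over
$[3,4]$.
\end{itemize}
There are boundedly many choices of $(w,H,V,b')$. The corresponding functions
make up $\mathcal F_0$. Their norms are bounded, and so are the
$(g,\phi)_\nabla$ with probability close to $1$.

\emph{Verification.} For large $n$, no continuum in $\{f_n\le-M\}$ joins $P_i$
to the boundary of its $d$-neighbourhood. So there is a Jordan curve around
$P_i$ in this neighbourhood on which $f_n+\phi\ge\Lambda$. A $u$-sequence
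crossing the left part cannot pass through a layer. It therefore meets $P_1$,
and hence the curve around $P_1$. The right part is the same. There are such
curves for $\tilde f_n$ as well, and the first path in \eqref{eq:gate2} joins
them at level at least $\lambda+\Delta/8$.

Finally, suppose that $c+\phi$ has a $u$-high crossing of the middle part. It
yields a $u$-sequence for $f_n+\phi$ that crosses $[3,4]\times(0,\pi)$ inside
this rectangle. Since $u>0$, this sequence eventually avoids $N_1\cup N_2$. It
also avoids the second path in \eqref{eq:gate2}, on which
$f_n+\phi<\lambda+\frac58\Delta<u$. It must therefore run through a layer,
where $\phi\le0$. This has been excluded.
\end{proof}

\subsection{Crossings of a long strip}
Let $\ell=8N$. Let $\cA$ be the event that some $u$-high continuum of $c$ in
$(-1,\ell+1)\times(0,\pi)$ meets both $\{\re z<0\}$ and $\{\re z>\ell\}$.

\begin{proposition}\label{prop:arm}
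For every $\beta>0$ there are $r_0,\varkappa>0$ with the following property.
For every $\alpha>0$ and every sufficiently large $N$ there is $\delta>0$ such
that, for all $\varphi$,
\[ \PR[\cA]\le e^{-(1-\alpha)\ell}. \]
If at least $\beta N$ of the blocks $B_0,\dots,B_{N-1}$ are favourable, then
$\PR[\cA]\le e^{-(1+\varkappa)\ell}$.
\end{proposition}
\begin{proof}
We may assume that $\alpha$ is small in terms of $\beta$. Call the first and
the last $\lceil\alpha N/4\rceil$ blocks the end zones, and let $I$ be the set
of the remaining favourable blocks. We use Proposition~\ref{prop:mod} twice.
For the blocks of $I$ we take $p$ depending on $\beta$ only, and this fixes
$r_0$. For the end zones we take $p$ depending on $\alpha$ and use only part
(a). By Proposition~\ref{prop:dec}(a) these choices can be made so that,
outside an event of probability $e^{-3\ell}$, each end zone contains a block
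where $\cG_k$ holds and, if $|I|\ge\beta N/2$, the event $\cG_k$ holds for at
least $\beta N/4$ blocks of $I$.

Let $L=[0,\ell]\times[\frac\theta2,\pi-\frac\theta2]$, with the smaller of the
two values of $\theta$. Say that $K$ \emph{encloses} $z$ if $K\cap L$ meets
every path from $z$ to $\partial\bS$. Two of the points $z_k,z_k'$ are
\emph{linked} if one continuum encloses both, and this continuum is $u$-high
for $c$ or $(\lambda+\Delta/8)$-high for $\tilde c$. Let $\cC$ be the event
that a chain of links joins the two end zones.

\emph{Step 1: chains are rare.} We claim that, for fixed $N$,
\begin{equation}\label{eq:chain}
\PR[\cC]\le CN^3e^{-(1-\alpha/2)\ell}+o(1)\qquad
\text{as $\delta\to0$, uniformly in $\varphi$.}
\end{equation}
For $j=0,\dots,\ell$, let $\bS_j^\pm$ be the two sides of the level line with
$l^+=\partial\bS\cap\{\re z<j\}$. Suppose that $z\in\bS_j^-$ and $w\in\bS_j^+$
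are linked by $K$. Then $K$ meets $\bS_j^+$. It also meets a compact set
$K_0\subset\bS_j^-$ determined by the level line, namely the part in $L$ of a
path in $\bS_j^-$ from $z$ to $\partial\bS$. For $\tilde c$ this contradicts
the barrier. For $c$, explore $A_{-2\delta,2\lambda-2\delta}$ of the zero
boundary field $g+m+\lambda$ in $\bS_j^-$. If $K_0$ lies in a component of
label $-2\delta$, we contradict Proposition~\ref{prop:trap}(a), because
$m+\lambda\ge0$ and $u>\Lambda-2\delta$. By (T1) this is the case with
probability $1-o(1)$, and this probability does not involve the rule.

Up to probability $o(1)$, then, $\cC$ implies that some $z$ in the first zone
and some $w$ in the last lie on the same side of every one of these lines. In
that case $w\in\bS_0^+$, or $z\in\bS_\ell^-$, or $z\in\bS_j^-$ and
$w\in\bS_{j+1}^+$ for some $j$. By \eqref{eq:hm},
$\PR[z\in\bS_j^-]\le Ce^{\re z-j}$ and $\PR[w\in\bS_j^+]\le Ce^{j-\re w}$. By
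\eqref{eq:FKG}, each of these $\ell+2$ events has probability at most
$Ce^{-\re(w-z)}$. Summing over $z$ and $w$ gives \eqref{eq:chain}.

\emph{Step 2: one crossing produces many chains.} Let $\cA'$ be the event that
$\cA$ holds and each end zone contains a block where $\cG_k$ holds. Fix
$J\subset I$, and suppose that $\cA'$ and all the $\cG_k$, $k\in J$, hold. Let
$\phi$ be the sum of the functions from Proposition~\ref{prop:mod}(b) for the
blocks of $J$ and of the functions from Proposition~\ref{prop:mod}(a) for one
block in each end zone.

For $c+\phi$, the closed blocks among $B_0,\dots,B_{N-1}$ are exactly those of
$J$, since $\phi\ge0$ on the others and $\cA$ holds. Moreover
$(c+\phi,\tilde c+\phi)$ belongs to $\cC$. Indeed, let $k<k'$ be consecutive
modified blocks. The event $\cA$ provides a $u$-sequence crossing the region
between their middle parts, and $\phi\ge0$ in that region. This sequence meets
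the Jordan curves around $z_k'$ and $z_{k'}$, so these two points are linked.
For $k\in J$, the points $z_k$ and $z_k'$ are linked by $\tilde c+\phi$.

Split our event according to the choice of $\phi$ and apply \eqref{eq:CM}:
\[ \PR\Big[\cA'\cap\bigcap_{k\in J}\cG_k\Big]\le C_2N^2\,C_1^{|J|}\;
\PR[\,\cC,\ \text{the set of closed blocks is }J\,]. \]
Here $C_2$ depends on $\alpha$, while $C_1$ depends on $\beta$ and not on
$\alpha$. The events on the right are disjoint for different $J$. Multiply by
$C_1^{-|J|}$ and sum over $J$:
\[ \EX\Big[\mathbf 1_{\cA'}\,(1+1/C_1)^{\#\{k\in I\,:\,\cG_k\text{ holds}\}}\Big]
\le C_2N^2\,\PR[\cC]. \]
Put $\varkappa=\min\big(\frac12,\frac\beta{64}\log(1+1/C_1)\big)$ and assume
$\alpha\le\min(\varkappa,\beta/2)$. Both bounds now follow from
\eqref{eq:chain}, on taking $N$ large and then $\delta$ small.
\end{proof}

\subsection{The boundary constant}\label{sec:const}
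\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\Psi$ map $\bH$ conformally onto a bounded domain $D$, and pull everything
back to $\bH$. Fix a compact $K\subset\bH$. We show that for some $\delta>0$,
independent of $\Psi$ and $K$, almost surely the $u$-high continua meeting $K$
do not accumulate on $[0,1]$. Finitely many choices of $\Psi$ cover the
boundary of $D$, so this gives the contradiction $\Lambda\le\Lambda-\delta$.
In this proof $C$ and $O(1)$ may depend on $\Psi$ and $K$.

For a dyadic interval $I\subset[0,1]$ with centre $y_I$, put
$d(I)=|I|\,|\Psi'(y_I+i|I|)|$. By Koebe's theorem, $\sum_Id(I)^2$ is at most a
constant times the area of $D$. Take a large $n$ such that at least $n/3$ of
the scales $2^{-1},\dots,2^{-n}$ are favourable. The maximal intervals with
$d(I)\le2^{-n}$ partition $[0,1]$, and there are at most $C4^n$ of them.

Fix one of them and put $T=\log(1/|I|)$. The coordinate $\log(z-y_I)$ maps
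$\bH$ onto $\bS$. Let $E_I$ be the event that a $u$-high continuum joins $K$ to
$B(y_I,|I|)$. On $E_I$ the strip is crossed over a length $T-O(1)$. Along this
stretch the numbers $d_k$ pass from order $2^{-n}$ to order $1$, by factors of
at most $C_0$. Each block accounts for a bounded number of dyadic scales. Hence
the stretch contains at least $5\beta n$ favourable blocks when $n$ is large,
with an absolute constant $\beta>0$. The value of $r_0$ affects this count only
by $O(1)$. In particular $T\ge\beta n$.

Apply Proposition~\ref{prop:arm} with this $\beta$. Divide the stretch into
pieces of length $\ell$, separated by gaps of length $\ell'\in8\mathbb N$. By
Proposition~\ref{prop:dec}(a), $\PR[E_I]$ is at most the product of the
crossing probabilities of the pieces, raised to the power $\tanh(\ell'/2-1)$.

If $T\le10n$, a fraction at least $4\beta$ of the blocks is favourable. When
$\ell'/\ell<\beta$, the second bound of Proposition~\ref{prop:arm} then applies
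to a fraction at least $\beta$ of the pieces. Choose $\alpha$ small, then
$\ell'$ large, then $\ell$ large, and finally $\delta$. For some $\varkappa'>0$
we obtain
\[ \PR[E_I]\le Ce^{-(1+\varkappa')T}\le C|I|\,e^{-\varkappa'\beta n}. \]
If $T>10n$, the first bound of Proposition~\ref{prop:arm} gives
$\PR[E_I]\le Ce^{-T/2}\le Ce^{-5n}$. Altogether,
\[ \sum_I\PR[E_I]\le Ce^{-\varkappa'\beta n}+C4^ne^{-5n}, \]
which tends to $0$ along the admissible $n$. The discs $B(y_I,|I|)$ cover a
neighbourhood of $[0,1]$, so the claim follows.
\end{proof}

\subsection{Comparison of normalized rules}
\begin{proof}[Proof of Theorem~\ref{thm:rigid}(b)]
By absolute continuity we may use the zero boundary field in
$D=\psi((-2,2)^2)$. We describe sets in the coordinates $(x,y)$ given by
$\psi$. Let $l^-$ be the left side of $D$ and $l^+$ the other three sides. Fix
a countable, uniformly dense subset of $C_c^\infty(D)$. Almost surely,
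Proposition~\ref{prop:trap}(a) and its dual hold for
$(g+\phi,c_i+\phi)$, for all $\phi$ in this set.

Let $f_n^i\to c_i$, and suppose that $X^{c_1}(s')<b<X^{c_2}(s)$. Take
$s<s''<s'$ and put $H=Q_s$ and $V=Q_{s''}$. For some $\tau\in(0,\lambda/4)$ and
large $n$, we have $f_n^1<b-\tau$ on a left--right crossing of $V$, and
$f_n^2>b+\tau$ on a top--bottom crossing of $H$.

Consider the layers of width $\theta$ along the middle halves of the left, top
and bottom sides of $D$. By Proposition~\ref{prop:trap}(c) and duality there is
a random $\theta>0$ with the following property. For every $\theta'<\theta$ and
large $n$, the left layer contains a path from depth $\theta'$ to depth
$\theta$ on which $f_n^1<\lambda/2$, and the other two layers contain such
paths on which $f_n^2>-\lambda/2$. We may also assume that $\theta<s$, that
$m<-3\lambda/4$ on the left layer, and that $m>3\lambda/4$ on the other two.

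Extend $V$ to the left, and $H$ upwards and downwards, by rectangles that reach
depth $\theta$. Choose $\phi$ in the countable set so that, up to an error
$\tau/2$,
\begin{itemize}
\item $\phi+m\le-b$ on $V$, and $\phi+m\ge-b$ on $H$;
\item $\phi\le0$ on the left layer, and $\phi\ge0$ on the other two;
\item $\phi\le-M$ near the left rectangle, and $\phi\ge M$ near the other two.
\end{itemize}
By Proposition~\ref{prop:trap}(b), for large $M$ and $n$ the left rectangle is
closely surrounded by a Jordan curve on which $f_n^1+\phi+m<-1$. Likewise the
other two are closely surrounded by curves on which $f_n^2+\phi+m>1$.

Join the pieces and let $n\to\infty$. For every $\theta'$ we get two continua.
The first, $K^-$, is $(-\tau/2)$-low for $c_1+\phi+m$ and runs from depth
$\theta'$ in the left layer to $\{x=1+s''\}$. The second, $K^+$, is
$(\tau/2)$-high for $c_2+\phi+m$, lies in $\{|x|<1+s''\}$, and runs from depth
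$\theta'$ in the bottom layer to depth $\theta'$ in the top layer.

Let $D^\pm$ be the sides of the level line of $g+\phi+m$. This line touches
$\partial D$ only at its endpoints. So for small $\theta'$ the part of the left
layer of depth at most $\theta'$ lies in $D^-$, and the corresponding parts of
the other layers lie in $D^+$. By Proposition~\ref{prop:trap}(a), $K^+$ misses
$D^-$ and $K^-$ misses $D^+$. The first fact confines the connected set $D^-$
to the left of $K^+$, so $\overline{D^-}$ misses $\{x=1+s''\}$. The second says
that $K^-\subset\overline{D^-}$. This is a contradiction.
\end{proof}

\section{Liouville metrics with a large parameter}\label{sec:metric}

\subsection{Weighted lengths and landscapes}
For a continuous function $f$, a number $\xi>0$ and a compact set $Z$, put
\[ \mathrm{cost}(Z)=\frac1\xi\log\int_Ze^{\xi f}\,\ud\mathcal H^1 . \]
For a family $\cO$ of continua, let $\lo^f_\xi(\cO)$ be the infimum of the
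costs of its members. Let $\hi^f_\xi(\cO)$ be the infimum of the costs of the
compact sets that meet every member. For $\cO=\cO_r$, these correspond to
distances across and around an annulus. When $\xi_n\to\infty$, we say that
$(f_n,\xi_n)$ converges to $c$ if \eqref{eq:gamma} holds with $\lo_{\xi_n}$ and
$\hi_{\xi_n}$ in place of $\lo$ and $\hi$. The next two propositions are proved
in the appendices.

\begin{proposition}\label{prop:real}
Let $\xi_n\to\infty$. There are measurable maps $R_n:C(\bC)\to C(\bC)$ such
that, along any subsequence and for any functions $f_n$, the convergence
$R_nf_n\to c$ implies $(f_n,\xi_n)\to c$.
\end{proposition}

\begin{proposition}\label{prop:base}
The variables $\hi^{h^\eps}(\overline{\cO_1})$ and
$-\lo^{h^\eps}(\overline{\cO_1})$ are bounded above in probability, uniformly
in $0<\eps\le1$.
\end{proposition}

Let $\xi_n\to\infty$ and $\eps_n\to0$, and let $b_n$ be any real numbers. Every
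subsequential limit of $(h,R_n(h^{\eps_n}-b_n))$ is given by a rule satisfying
(Tra). Indeed, $\lo_\xi$ and $\hi_\xi$ are local, commute with translations and
are $1$-Lipschitz in $f$, and by \eqref{eq:gamma} they determine the limiting
landscape. Moreover $\phi^\eps\to\phi$ uniformly, and $((1-\chi)h)^\eps\to0$
locally uniformly in the interior of $\{\chi=1\}$. So
Proposition~\ref{prop:limit} applies. Its argument for (Add) also gives (Tra).

\subsection{Tightness at all scales}
Call $(\xi,\eps)$ \emph{good} if there is a real $b$ such that
\[ \PR\big[\hi_\xi^{h^\eps}(\cO_1)\le h_1(0)+b+W,\ \
\lo_\xi^{h^\eps}(\cO_1)\ge h_1(0)+b-W\big]\ge1-p_0 . \]
We fix $W$ so large that
\begin{equation}\label{eq:W}
\PR\big[\hi^c(\overline{\cO_1})\le h_1(0)+W-1,\ \
\lo^c(\overline{\cO_1})\ge h_1(0)-W+1\big]\ge1-p_0/2
\end{equation}
in two cases: for $c=h^\eps$ with $\eps\le1$, and for the landscape of any
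normalized rule. The first is possible by Proposition~\ref{prop:base}. For the
second, write $h$ in $B(0,4)$ as a zero boundary field plus a harmonic function
and use Proposition~\ref{prop:trap}(b), whose constant does not depend on the
rule.

\begin{proposition}\label{prop:good}
There is $\xi_0$ such that $(\xi,\eps)$ is good for all $\xi\ge\xi_0$ and
$\eps\le1$. Every sequence $(\xi_n,\eps_n)\to(\infty,0)$ has a subsequence
along which, for suitable $b_n$, the pair $(h^{\eps_n}-b_n,\xi_n)$ converges in
law, jointly with $h$, to the landscape of a normalized rule.
\end{proposition}
\begin{proof}
First consider a sequence $(\xi_n,\eps_n)\to(\infty,0)$ such that, for each
$k\ge1$, the pair $(\xi_n,8^k\eps_n)$ is good for large $n$. The field $h$ is
scale invariant modulo constants. So the inequality defining goodness holds for
$(\xi_n,\eps_n)$ with $\cO_r$ and $h_r(0)$, where $r=8^{-k}$, and with some
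constant $b_{n,k}$. Put $b_n=b_{n,1}$. Pass to a subsequence along which the
landscapes converge in law and $b_{n,k}-b_n\to a_k\in[-\infty,\infty]$ for all
$k$. By \eqref{eq:gamma} and Skorokhod's representation, the limit satisfies
(Tig). By Theorem~\ref{thm:rigid}(a) it is normalized once a constant is added
to $b_n$. Now \eqref{eq:W} and \eqref{eq:gamma} show that $(\xi_n,\eps_n)$ is
itself good for large $n$ in the subsequence.

Suppose that there are bad pairs $(\xi_n,\eps_n)$ with $\xi_n\to\infty$ and
$\eps_n\le1$. Replace $\eps_n$ by the largest bad value among the numbers
$8^k\eps_n\le1$. By the first paragraph, no subsequence of $(\eps_n)$ tends to
$0$. So we may assume that $\eps_n\to\eps>0$, and then $h^{\eps_n}\to h^\eps$
locally uniformly. A continuum through a point has length at least $t$ in the
disc of radius $t$ around that point, for small $t$. Hence
\[ \liminf\lo_{\xi_n}^{h^{\eps_n}}(\cO_1)\ge\lo^{h^\eps}(\overline{\cO_1}). \]
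If $v>\hi^{h^\eps}(\overline{\cO_1})$, then by compactness finitely many small
circles in $\{h^\eps<v\}$ meet all members of $\cO_1$. Hence
\[ \limsup\hi_{\xi_n}^{h^{\eps_n}}(\cO_1)\le\hi^{h^\eps}(\overline{\cO_1}). \]
By \eqref{eq:W}, the pair $(\xi_n,\eps_n)$ is good for large $n$, a
contradiction. This proves the first assertion. The first paragraph now applies
to every sequence, and gives the second.
\end{proof}

\subsection{Convergence of crossing distances}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalized rules exist by Proposition~\ref{prop:good}. Fix one. The process
$s\mapsto X^c(s)$ is finite by Proposition~\ref{prop:trap}(b), and it is
monotone. So it is continuous in probability outside a countable set. For $s$
outside this set put $X_h(Q_s)=X^c(s)$. By Theorem~\ref{thm:rigid}(b), this is
a function of $h$ and does not depend on the rule.

Property (i) follows from (Loc) and (Add). Conformal images of normalized rules
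are normalized, which gives (ii). For (iii), suppose that $\gamma$ crosses
$Q_{s'}$, $s'<s$, from top to bottom. Then every left--right crossing of $Q_s$
meets both sides of $\gamma$. By the dual of Proposition~\ref{prop:trap}(a), no
such crossing is low at a negative level. If $\gamma$ crosses $Q_{s'}$, $s'>s$,
from left to right, then in the same way no top--bottom crossing of $Q_s$ is
high at a positive level, and \eqref{eq:dual} gives $X_\Phi(Q_s)\le0$.

A continuum of finite length is arcwise connected. Therefore, if
$(h^{\eps_n}-b_n,\xi_n)\to c$, every limit point of
$\xi_n^{-1}\log D^{\xi_n,\eps_n}(Q_s)-b_n$ lies between $X^c(s)$ and
$X^c(s+)$. Along the subsequences of Proposition~\ref{prop:good}, these
variables thus converge in law, jointly with $h$, to $X_h(Q_s)$. The limit is a
function of $h$, so they converge in probability.

Fix one quadrilateral $Q^0$ with a non-exceptional parameter, and define
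$a(\xi,\eps)$ by
\[ \EX\arctan\big(\xi^{-1}\log D^{\xi,\eps}(Q^0)-a(\xi,\eps)\big)
=\EX\arctan X_h(Q^0). \]
Then $a(\xi_n,\eps_n)-b_n\to0$ along each of our subsequences. This proves the
convergence for $D^{\xi,\eps}$.

Finally, let $\xi_n\to\infty$. Choose $\eps_n\to0$ so fast that
\eqref{eq:sandwich} holds with probability tending to $1$ for each rational
pair $s<s'$, both for $\psi$ and for the embedding that defines $Q^0$. Since
$\xi_n^{-1}\log2\to0$, the variables
\[ \xi_n^{-1}\log D^{\xi_n}(Q)+\xi_n^{-1}\log\mathfrak a_{\eps_n}
-a(\xi_n,\eps_n) \]
converge in probability to $X_h(Q)$, for $Q=Q_s$ and for $Q=Q^0$. Defining
$a(\xi)$ from $D^\xi(Q^0)$ as above completes the proof.
\end{proof}

\appendix

\section{Harmonic measure and Proposition~\ref{prop:base}}\label{app:base}

The values of $h^\eps$ are of order $|\log\eps|^{1/2}$, and we must show that
its crossing levels are of order one. We explore a high cluster and average the
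field against harmonic measure on it. The errors made at the scale $\eps$ are
controlled by a bound which is uniform over all possible clusters.

Fix $r_1>0$; constants may depend on it. Let $\eps$ be small, and let $S$ run
over the closed squares of $\eps\bZ^2$ contained in $[-2,2]^2$. Let $\omega$
run over the harmonic measures, seen from $0$, of closed connected sets
$F\supset\bC\setminus\bD$ that miss $B(0,r_1/2)$.

\begin{proposition}\label{prop:greedy}
Let $Z_S\ge0$ be random variables such that, for all $y\ge0$ and all sets $\cS$
of squares,
\[ \PR[Z_S>y\text{ for all }S\in\cS]\le\big(Ce^{-\sqrt y}\big)^{|\cS|}. \]
Then $\EX\sup_\omega\sum_SZ_S\,\omega(S)$ is bounded uniformly in $\eps$.
\end{proposition}
\begin{proof}
By integration over $y$, it suffices to find $\varkappa>0$ with the following
property. If a random set $\mathcal B$ of squares satisfies
$\PR[\cS\subset\mathcal B]\le p^{|\cS|}$ for all $\cS$, where $p\le1$, then
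$\EX\sup_\omega\sum_{S\in\mathcal B}\omega(S)\le Cp^\varkappa$.

Let $z\in F$ and $t'\le t\le r_1/4$. Stop Brownian motion when it hits
$B(z,t/2)$. From there it hits $F$ before leaving $B(z,t)$ with probability
bounded below. By Beurling's estimate it reaches $B(z,t')$ before $F$ with
probability at most $C(t'/t)^{1/2}$. Hence
\[ \omega(B(z,t'))\le C(t'/t)^{1/2}\,\omega(B(z,t)). \]
Take a large absolute integer $M$, and consider the grid squares $R$ of side
$M^k\eps$, for $0\le k\le k_1$. Here $k_1$ is maximal with
$M^{k_1}\eps\le r_1/4$, and $k$ is called the level of $R$. The last inequality
gives $\omega(3R)\le\frac12\omega(3\hat R)$, where $\hat R$ is the parent of
$R$. So the weight $w(R)=2^{-k}\omega(3R)$ does not decrease from child to
parent.

Let $\varkappa=\log2/\log M^2$, and let $k\le k_1$ be maximal with
$M^{2k}p\le1$. If $k=k_1$, then $\omega(S)\le2^{-k_1}$, and the expectation is
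at most $C2^{-k_1}M^{2k_1}p\le Cp^\varkappa$. Otherwise $2^{-k}\le2p^\varkappa$.
For $R$ of level $k$, let $n_R$ be the number of squares of $\mathcal B$ in
$R$, and put $n_R=0$ at higher levels.

For each $t>0$, the squares of level at least $k$ with $w(R)>t$ form a set $T$
that is closed under taking parents. The number of such sets with $j$ elements
is at most $C^j$. For each of them,
\[ \EX\exp\sum_{R\in T}n_R\le(1+ep)^{M^{2k}j}\le e^{ej}. \]
By a union bound, $\Xi=\sup_T|T|^{-1}\sum_{R\in T}n_R$ has bounded expectation.
Integrating over $t$, we get for every $\omega$
\[ \sum_{S\in\mathcal B}\omega(S)\le\sum_{R\text{ of level }k}n_R\,w(R)
\le\Xi\sum_{R\text{ of level}\ge k}w(R)\le C\,2^{-k}\,\Xi. \qedhere \]
\end{proof}

\begin{proposition}\label{prop:first}
Let $U$ be open with connected complement and $B(0,2r_1)\subset U\subset\bD$.
Let $g$ be a zero boundary GFF in $U$, extended by zero. For $v\ge2$ and small
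$\eps$, the probability that a continuum in $\{g^\eps\ge v\}$ joins
$\partial B(0,r_1)$ to $\bC\setminus U$ is at most $C/v$, uniformly in $U$.
\end{proposition}
\begin{proof}
Put $t_S=\max_Sg^\eps-v$. Given $g$, declare the squares that miss $B(0,r_1)$
closed with probabilities $\pi(t_S)$, independently, and open otherwise. Here
$\pi=1$ on $(-\infty,-1]$, $\pi(t)=e^{1+1/t}$ on $(-1,0)$, and $\pi=0$ on
$[0,\infty)$. Let $\cC$ be the set of open squares joined to $\bC\setminus U$
by chains of touching open squares. Let $F$ be the closed $2\eps$-neighbourhood
of the union of $\bC\setminus U$ and these squares. Let $\omega$ and $G$ be the
harmonic measure and Green's function of $\bC\setminus F$ with pole $0$.

Let $\sigma_\eps$ be a smooth radial probability density supported in
$B(0,\eps)$, obtained by scaling. Put $\hat g=g*\sigma_\eps$ and
$\phi_\cC=G*\sigma_\eps\in C_c^\infty(U)$. Then
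$(g,\phi_\cC)_\nabla=\hat g(0)-\int\hat g\,\ud\omega$.

For a fixed set $\cC_0$, the function $\PR[\cC=\cC_0\,|\,g]$ is a product of
factors $1-\pi(t_S)$ over $\cC_0$ and of factors $\pi(t_S)$ over squares
contained in $F$. Since $\phi_{\cC_0}\ge0$, the factors of the first kind
increase in the direction $\phi_{\cC_0}$. Apply Gaussian integration by parts
in this direction and sum over $\cC_0$. As $\EX\hat g(0)=0$, we obtain
\begin{equation}\label{eq:ibp}
\EX\int\hat g\,\ud\omega\le\EX\sum_{S\subset F}Z_S\,
\max_S\,(\rho_\eps*\phi_\cC),\qquad
Z_S=\frac{|\pi'(t_S)|}{\pi(t_S)}\,\mathbf 1\{S\text{ is closed}\}.
\end{equation}
Given $g$, the $Z_S$ are independent, and $\PR[Z_S>y\,|\,g]\le e^{1-\sqrt y}$.
For $z\in F$ and $t\le r_1/16$ we have $G\le C\omega(B(z,4t))$ on $B(z,t)$, as
one sees by stopping Brownian motion on $B(z,2t)$. So for $S\subset F$ the
Gaussian decay of $\rho_\eps$ gives
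\[ \max_S\,(\rho_\eps*\phi_\cC)\le
C\sum_{S'}e^{-\dist(S,S')/\eps}\,\omega(S')+Ce^{-1/\eps}. \]
Apply Proposition~\ref{prop:greedy} to each lattice translate of the family
$(Z_S)$. It shows that the right-hand side of \eqref{eq:ibp} is bounded.

Next, let $Z_S'$ be the supremum of $|\hat g(z)-g^\eps(z')|$ over $z\in S$ and
$|z'-z|\le4\eps$. If $\dist(S,\bC\setminus U)\le2\eps$, add $\sup_S|\hat g|$ to
it. These are seminorms of $g$. The Poincar\'e inequality gives
$\sum_SZ_S'(f)^2\le C\|f\|_\nabla^2$ for $f\in H_0^1(U)$; for the added term we
use that $\bC\setminus U$ is connected. The same inequality bounds the
variances of the fields in the definition of $Z_S'$ and of their derivatives at
the scale $\eps$, so $\EX Z_S'\le C$. Gaussian concentration now gives
\[ \PR\Big[\sum_{S\in\cS}Z_S'>(C+y)|\cS|\Big]\le e^{-y^2|\cS|/C}. \]
By Proposition~\ref{prop:greedy}, $\EX\sum_SZ_S'\,\omega(S)\le C$.

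Let $z\in S$ be a point of the support of $\omega$. If $z$ is within $2\eps$ of
a square of $\cC$, then $\hat g(z)\ge v-1-Z_S'$. Otherwise $z$ is within
$2\eps$ of $\bC\setminus U$, and $\hat g(z)\ge-Z_S'$. On the event $E$ of the
statement, $\cC$ crosses the annulus $\{\frac54r_1<|z|<\frac74r_1\}$, so the
points of the first kind have harmonic measure at least $1/C$. Therefore
\[ (v-1)\,\PR[E]/C-C\le\EX\int\hat g\,\ud\omega\le C. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $g$ be a zero boundary GFF in $\bD$, and let $O$ be the component of $0$ in
$\bD\setminus A_{-2\lambda,2\lambda}$. Choose $0<r_1<r_2<1$ so that the event
$E=\{B(0,2r_1)\subset O\subset B(0,r_2)\}$ has positive probability. Let
$H(\eps,v)$ be the event that a continuum in $\{g^\eps\ge v\}$ joins the
circles of radii $r_1$ and $r_2$. Let $\eps_n\to0$ and $v_n\to\infty$.
Conditioning on the two-valued set, whose labels are bounded, we get from
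Proposition~\ref{prop:first} that $\PR[E\cap H(\eps_n,v_n-C)]\to0$ for every
$C$. By \eqref{eq:CM}, it follows that
$\PR[g+\phi\in E,\ g\in H(\eps_n,v_n)]\to0$ for every
$\phi\in C_c^\infty(\bD)$. By \eqref{eq:01}, $\PR[H(\eps_n,v_n)]\to0$.

Cover the circle $\{|z|=\frac32\}$ by finitely many discs $B(w,r_1/4)$ centred
on it. Each member of $\overline{\cO_1}$ meets one of these discs and leaves
the corresponding $B(w,1/4)$. In $B(w,1/4)$, the field $h$ is a zero boundary
GFF plus a harmonic function. After rescaling, the first paragraph gives the
bound for $\hi^{h^\eps}$ as $\eps\to0$. For $\eps$ bounded away from $0$ the
bound follows from continuity. The bound for $\lo^{h^\eps}$ follows on
replacing $h$ by $-h$.
\end{proof}

\section{Weighted lengths and Proposition~\ref{prop:real}}\label{app:real}

Fix $\tau>0$ and finitely many pairs $(\cO_i,\phi_i)$, with $\cO_i$ nonempty,
open and relatively compact. We claim that if $\xi$ is large in terms of these
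data only, then for every $f\in C(\bC)$ there is $f'\in C(\bC)$ such that, for
all $i$,
\begin{equation}\label{eq:real}
\begin{gathered}
\lo_\xi^{f+\phi_i}(\overline{\cO_i})-3\tau<\lo^{f'+\phi_i}(\cO_i)
<\lo_\xi^{f+\phi_i}(\cO_i)+3\tau,\\
\big|\hi^{f'+\phi_i}(\cO_i)-\hi_\xi^{f+\phi_i}(\cO_i)\big|<3\tau .
\end{gathered}
\end{equation}
All these quantities are finite. Indeed, $\cO_i$ contains a polygonal
continuum, a fine grid meets all members of $\cO_i$, and a set of very small
length misses some small translate of that polygonal continuum.

For each $i$, choose a member of $\cO_i$ and a compact set meeting all members,
whose costs for $f+\phi_i$ are within $\tau$ of the two infima. These sets can
be taken in a fixed compact region. Cut them into closed pieces along a fixed
grid, on whose squares every $\phi_i$ oscillates by less than $\tau$. The
number $n_1$ of pieces does not depend on $f$ or $\xi$. Give each piece its
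cost for $f$ as a value, replacing $-\infty$ by a very negative number. Let
$F(z)$ be the least value of a piece containing $z$, and $+\infty$ if there is
none. The function $F$ is lower semicontinuous.

On each of the two sets chosen for $i$, the function $F+\phi_i$ is at most the
cost of that set plus $\tau$. This gives the upper bounds in \eqref{eq:real}
for $F$. Conversely, the compact set $\{F+\phi_i\le v\}$ has cost at most
$v+\tau+\xi^{-1}\log n_1$ for $f+\phi_i$. It meets every member of $\cO_i$ if
$v\ge\hi^{F+\phi_i}(\cO_i)$, and it contains a member of $\overline{\cO_i}$ if
$v>\lo^{F+\phi_i}(\overline{\cO_i})$. This gives the lower bounds for $F$ once
$\xi^{-1}\log n_1<\tau$.

The continuous functions $F_k(z)=\inf_w(F(w)+k|z-w|)$ increase to $F$. Their
values of $\hi$ on $\cO_i$ increase to that of $F$. By compactness, the limit
of their values of $\lo$ on $\cO_i$ lies between the values for $F$ on
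$\overline{\cO_i}$ and on $\cO_i$. So $f'=F_k$ satisfies \eqref{eq:real} for
large $k$. The inequalities are strict, so we may instead take the first
suitable function from a fixed countable dense list. This makes $f'$ a
measurable function of $f$.

Finally, let $\cO_i$ run over a countable base that is closed under finite
unions, and let $\phi_i$ run over a countable dense set. Define $R_nf=f'$,
letting the number of pairs grow and $\tau$ decrease slowly enough with $n$. If
$R_nf_n\to c$, then \eqref{eq:real}, the monotonicity in $\cO$ and the
semicontinuity of the limit give \eqref{eq:gamma} for $(f_n,\xi_n)$. \qed

\end{document}
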